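\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\sm}{\setminus}
\newcommand{\se}{\subseteq}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A sharp transition to large cycles on a lattice]
{A sharp transition to large cycles in lattice permutations
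related to the Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the interchange process with weight
$\theta^{\#\mathrm{cycles}}$, for real $\theta>2$, on $\ZZ^d$ with a
fixed large number of vertices at each site. For $d\geq3$ we prove
that there is a single critical temperature. Above it the cycle
lengths have stretched exponential tails. At every lower temperature,
arbitrarily long cycles cover a fraction of the vertices that is
bounded away from zero. For integer $\theta$ this gives a finite-range
quantum ferromagnet with $SU(\theta)$ symmetry that has a unique Curie
point, at which the spontaneous magnetization jumps.
\end{abstract}

\maketitle

\section{Introduction}

Put a particle on each vertex of a graph, and let the two particles on
each edge trade places at the times of a Poisson process. The
permutation seen at time $\beta$ is the interchange process.
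Schramm~\cite{schramm} found the time at which large cycles appear on
the complete graph. T\'oth~\cite{toth} showed that, if each cycle is
given weight $\theta=2$, the cycles describe the quantum Heisenberg
ferromagnet at inverse temperature $\beta$.

Bj\"ornberg~\cite{bjo} proved that for any weight $\theta>1$ there are
large cycles on $K_n$ when $\beta=\la/n$ with $\la>\theta$. He pointed
to two problems: to show that a single critical value separates small
cycles from large ones, and to pass from $K_n$ to a lattice. The first
is difficult because a transposition can split a cycle as well as join
two, so there is no evident monotonicity in $\beta$. On lattices, the
known results concern either small or large $\beta$.

Here we solve the two problems together, for all $\theta>2$, on a
family of $d$-dimensional lattices of bounded degree. The transition
turns out to be discontinuous.

\subsection{Model and main result}

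Fix $n$. To each \emph{site} $b\in\ZZ^d$ attach a \emph{block} of $n$
vertices. Join two vertices by an edge if their sites are equal or
nearest neighbours. For finite $\La\subset\ZZ^d$ let $G_\La=(V,E)$ be
the subgraph formed by the blocks of $\La$. We write
\[
\Delta=(2d+1)n,\qquad \beta=\la/\Delta .
\]
Under $\PP_1$, let $\om$ be a rate 1 Poisson process on
$E\times[0,\beta]$. Its points are called \emph{crosses}. Each acts as
a transposition, and their time-ordered product is a permutation $\pi$
of $V$, with $\ell(\om)$ cycles. The measure of interest is
\[
d\PP_\theta=Z^{-1}\theta^{\ell(\om)}\,d\PP_1,\qquad
Z=\EE_1[\theta^{\ell}].
\]
We let $\La$ increase to $\ZZ^d$ through cubes, \emph{keeping $n$
fixed}. The free energy
\[
z(\la)=\lim |V|^{-1}\log (e^{\beta|E|}Z)
\]
exists by the usual argument, since one cross changes $\ell$ by one.
It is convex in $\log\la$. Let $\rho_k$ be the fraction of vertices in
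cycles of length greater than $k$, and put
\[
\la_*=2\,\frac{\theta-1}{\theta-2}\log(\theta-1),\qquad
m_*=\frac{\theta-2}{\theta-1}.
\]

\begin{theorem}\label{main}
Let $d\geq2$, $\theta>2$ and $\eps>0$. For every sufficiently large
$n$ there is a number $\lc$, with $|\lc-\la_*|\leq\eps$, such that the
following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\la<\lc$, there are $a,C>0$ such that
$\PP_\theta(\rho_k\leq Ce^{-k^a})\to1$ for every $k$.
\item If $\la>\lc$ and $d\geq3$, then
$\PP_\theta(\rho_k\geq m_*-\eps)\to1$ for every $k$.
\item The jump $z'(\lc+)-z'(\lc-)$ is within $\eps$ of
$\frac{(\theta-2)^2}{2\theta(\theta-1)}$.
\end{enumerate}
In \textup{(i)} and \textup{(ii)} the convergence is exponentially fast
in $|\La|$.
\end{theorem}

The proof starts from a variant of the colourings in~\cite{bgj,bjo},
in which only tree-like clusters can be white. This turns the model
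into an Ising-type model with a weak non-local perturbation. We show
that at every $\la$ one of its two phases is stable. The framework is
Pirogov--Sinai theory, with an induction on volumes as in
Zahradn\'{\i}k~\cite{zah}. However, the ordered phase should have
slowly decaying correlations, so we use an entropy inequality in place
of the cluster expansion. It then remains to show that cycles are
small throughout one phase and large throughout the other.

On the complete graph the critical point was found by
T\'oth~\cite{toth-bec} and Penrose~\cite{penrose} for $\theta=2$.
Bj\"ornberg~\cite{bjo2} treated integers $\theta\geq3$, where it equals
$\la_*$ and the transition is discontinuous. Hammond~\cite{hammond}
proved sharpness for $\theta=1$ on trees of high degree. For large
cycles on Hamming graphs and random regular graphs
see~\cite{akm,poud}.

On $\ZZ^d$ the cycles are small for small $\beta$~\cite{guw}. For
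large $\beta$, Elboim and Sly~\cite{es} obtained infinite cycles when
$\theta=1$ and $d\geq5$, and a recent preprint of OpenAI~\cite{oai}
proves spontaneous magnetization when $\theta=2$ and $d\geq3$. From
the latter we borrow an important device: pin some vertices, expose
the cycles that miss the pins, and compare what remains with a Markov
chain through a determinant identity and an energy estimate. The
argument in~\cite{oai} needs nearly all vertices to lie on long
cycles. That is false near $\lc$, and we use the device differently.
For classical systems near a mean-field limit, discontinuous
transitions were proved by reflection positivity in~\cite{bc} and by
Pirogov--Sinai theory in~\cite{gm,lmp}.

\subsection{Relation to the Heisenberg model}

For integer $\theta$, let $T_{uv}$ exchange the factors $u$ and $v$ of
$(\mathbb C^\theta)^{\otimes V}$. The Hamiltonian
$-\sum_{uv\in E}T_{uv}$ defines the $SU(\theta)$ Heisenberg ferromagnet,
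and its partition function is $e^{\beta|E|}Z$. For $\theta=3$ this is
the spin-1 model with
$T_{uv}=\mathbf S_u\cdot\mathbf S_v+(\mathbf S_u\cdot\mathbf S_v)^2-1$.
A field $h$ favouring one basis state replaces $Z$ by
\[
Z(h)=\EE_1\Big[\prod_{\gamma}(e^{h|\gamma|}+\theta-1)\Big],
\]
a product over the cycles; see~\cite{bjo2}. Define the spontaneous
magnetization $m(\la)$ by writing the right derivative of
$\lim|V|^{-1}\log Z(h)$ at $h=0$ as
$\frac1\theta+\frac{\theta-1}\theta m(\la)$. For $d\geq3$,
Theorem~\ref{main} gives
\[
m(\la)=0\ \text{ for all }\la<\lc,\qquad
m(\la)\geq m_*-\eps\ \text{ for all }\la>\lc .
\]
Indeed, $\log\frac{e^{hj}+\theta-1}{\theta}$ is at least
$\max\{hj/\theta,\,hj-\log\theta\}$. The lower bound follows from (ii)
on letting $k\to\infty$ with $h$ fixed. The same quantity is at most
$hj$, and at most $hj/\theta+h^2kj$ when $j\leq k$. The upper bound
follows from the exponential estimate in (i), on letting
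$h\downarrow0$ and then $k\to\infty$.

\subsection*{Outline and notation}

Section~\ref{col-sect} contains the colouring-lemma and some estimates
on loops. In Section~\ref{crit-sect} we construct $\lc$ and prove
(iii). Parts (i) and (ii) are proved in Sections~\ref{small-sect}
and~\ref{large-sect}.

We write $q=\theta-1$ and $\PP=\PP_\theta$, and we take $\eps$ small.
Distances in $\ZZ^d$ are in the supremum norm. Points at distance one
\emph{touch}, and nearest neighbours are \emph{adjacent}. The set of
points of $A$ that touch its complement is $\partial A$. Unless stated
otherwise, $1/(2\theta)\leq\la\leq\theta^2$.

We choose, in this order, a small $\zeta>0$, a large $K_0$, a small
$\delta>0$, a large multiple $K$ of $K_0$, and a large $n$. Positive
constants $c,C$ may depend on $d,\theta,\eps,\zeta,K_0$. Constants
$c',C'$ may also depend on $\delta,K$. We set
\[
T=nK^{d-1},\qquad \alpha=\delta^{1-1/(2d)}.
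\]
The lattice is tiled by cubes of side $K$, called \emph{cells} and
indexed by $\ZZ^d$.

A variable $0\leq Y\leq|V|$ has \emph{density at most $r$} if
$\PP(Y>r'|V|)$ is exponentially small in $|V|$ for every $r'>r$.
Equivalently, for every $r'>r$ there is $t>0$ with
$\limsup|V|^{-1}\log\EE[e^{tY}]\leq tr'$. Such bounds add over finite
sums. One cross changes $|V|\rho_k$ by at most $2k$, so by the second
form we may assume that $\La$ is a cube of cells.

\section{Colouring-lemma}\label{col-sect}

Draw a vertical line $\{u\}\times[0,\beta]$ over each vertex, with
periodic time. Following the lines upwards and jumping at the crosses
gives one \emph{loop} for each cycle. Adding a cross either merges two
loops or splits one. The crosses also form a multigraph on $V$, whose
components are the \emph{clusters}. A cluster that is a tree carries
exactly one loop. All other loops are called \emph{complex}. This
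property can be read off the loop itself: a loop is not complex if and
only if it traverses each of its crosses twice and these form a tree.

Given $\om$, colour each tree cluster white with probability
$q/\theta$, independently. Colour all other vertices red. The
\emph{profile} $x=(x_b)_{b\in\La}$ records the fraction of red vertices
in each block. For $x\in[0,1]$ and $y=1-x$ let
\[
g(x)=x\log x+y\log y+\frac{\la\theta}{2q}xy
+\frac{q-1}{2q}(\la-\la_*)y+\text{const},
\]
normalized so that $\min g=0$. With $\kappa=\la\theta/(2q(2d+1))$, put
\[
H_\La(x)=\sum_{b\in\La}g(x_b)
+\kappa\sum_{\{b,b'\}\se\La\text{ adjacent}}(x_b-x_{b'})^2 .
\]

\begin{lemma}\label{col-lem}
Given the colours, the red and white crosses are independent. The red
ones have law $\PP_1$ weighted by $\theta^{\#\text{complex loops}}$;
let $R_\La(x)$ be the normalizing constant. The white ones form a
Poisson process of rate $1/q$ conditioned to be a forest; let
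$F_\La(x)$ be the probability of this condition. The probability of
the profile $x$ is proportional to
\[
w_\La(x)=e^{-nH_\La(x)}R_\La(x)F_\La(x)\prod_{b\in\La}h_n(x_b)
\]
times a factor $e^{O(n|\partial\La|)}$ that depends only on the profile
on $\partial\La$. Here $|\log h_n|\leq C\log n$.
\end{lemma}

\begin{proof}
Write the weight of a tree as $\theta=1+q$, with $1$ for red and $q$
for white. A white forest with $j$ vertices and $i$ crosses then has
weight $q^{j-i}$. The factor $q^{-i}$ changes the rate to $1/q$, at the
price $e^{-\beta(1-1/q)}$ for each white edge. An edge between
different colours carries no cross, at the price $e^{-\beta}$. This
gives the conditional laws.

An adjacent pair of blocks thus contributes
$\exp(-\frac{n\la}{2d+1}B(x_b,x_{b'}))$, where
\[
B(x,x')=xy'+x'y+(1-\tfrac1q)yy'
=\tfrac12B(x,x)+\tfrac12B(x',x')+\tfrac{\theta}{2q}(x-x')^2 .
\]
A single block contributes
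$\binom n{nx}q^{ny}\exp(-\frac{n\la}{2(2d+1)}B(x,x)+O(1))$. Now collect
terms and use Stirling's formula.
\end{proof}

The function $g$ is a Curie--Weiss potential whose field vanishes at
$\la_*$. Its critical points solve $xe^{-\la x}=(y/q)e^{-\la y/q}$, and
$1/\theta$ is always one of them. Note that $\la_*<\theta$. Let
$x_-=1/\theta$, which is a minimizer for $\la\leq\la_*$. For
$\la\geq\la_*$ let $x_+$ be the minimizer in $[q/\theta,1)$, and for
$\la\leq\la_*$ let $x_+=q/\theta$. Put $a_+=\max\{\la_*-\la,0\}$ and
$a_-=\max\{\la-\la_*,0\}$. The minima are non-degenerate, so
\begin{equation}\label{wells}
g(x)\geq c\min_{\phi=\pm}\{(x-x_\phi)^2+a_\phi\},\qquad
g(x_\phi)\leq Ca_\phi .
\end{equation}
From the critical point equation and $\la_*<\theta$ we also get
\begin{equation}\label{subcrit}
\la(1-x_\phi)/q\leq1-c\quad\text{when }a_\phi\leq c .
\end{equation}
Finally, for a box $Q$ whose sides differ by a factor at most 2,
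\begin{equation}\label{iso}
\min_{\phi=\pm}\sum_{b\in Q}(x_b-x_\phi)^2
\leq C\big(H_Q+H_Q^{d/(d-1)}\big).
\end{equation}
To see this, sort the sites according to which of $x_\pm$ is nearer.
By~\eqref{wells}, at most $CH_Q$ adjacent pairs are sorted differently.
By the isoperimetric inequality in $Q$, the smaller class has at most
$CH_Q^{d/(d-1)}$ sites.

\subsection{Counting loops}

Consider a subgraph of $G_\La$ in which the vertices of each block
still form a clique. A law for its crosses is \emph{tame} if adding a
cross $e$ multiplies its density with respect to $\PP_1$ by a factor
$r(e,\om)\in[1/C,C]$. The Mecke formula then reads
\[
\EE\sum_{e\in\om}f(e,\om\sm e)=\int\EE[r(e,\om)f(e,\om)]\,de .
\]
The law lies stochastically between Poisson processes of rates
$\inf r$ and $\sup r$; see~\cite{gk}.

Let $\beta_0=\min\{\la,\theta^2\}/\Delta$, so that $\beta_0=\beta$ in
our standing range. In the following definitions only times in
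$[0,\beta_0]$ count. For a set $Q$ of sites, the \emph{$Q$-clusters}
are formed by the crosses with both ends in $Q$. Let $\xi'_Q$ be the
number of them that are not trees. Call two vertices in $Q$ equivalent
if some loop visits both, and take the transitive closure. Let $\xi_Q$
be the number of loops visiting $Q$ minus the number of classes.

Each $Q$-cluster lies in one class. Therefore \emph{any $j$ of the
$Q$-clusters are visited by at most $j+\xi_Q$ loops.} One cross changes
$\xi_Q$ by at most 2. The next lemma rests on Schramm's observation
that small pieces are rarely split off~\cite{schramm}.

\begin{lemma}\label{xi-lem}
For all $\la$ and any tame law, $\EE[\xi_Q+\xi'_Q]\leq C|Q|\sqrt n$.
This also holds conditionally on the crosses that have an end at
distance more than $2$ from $Q$.
\end{lemma}

\begin{proof}
Let $Q'$ consist of $Q$ and the sites touching it. Call a loop
\emph{light} if it visits at most $\sqrt n$ vertices in $Q'$. The
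crosses cut the lines over $Q'$ into at most $Cn|Q|$ intervals on
average. So on average at most $C|Q|\sqrt n$ loops are not light.

In a class visited by several loops, each loop shares a vertex of $Q$
with another. It therefore traverses a cross at $Q$ whose two sides
lie on different loops. Consider those crosses of this kind for which
one of the two loops is light. Fix $(u,t)$. Inserting $(uv,t)$ splits
off a light loop only if $v$ is among the first or last $\sqrt n+1$
vertices of $Q'$ that the loop from $(u,t)$ passes at time $t$. By the
Mecke formula, the mean number of these crosses is at most
$C\beta_0\,n|Q|\sqrt n$. This bounds $\EE\xi_Q$.

At most $|Q|\sqrt n$ of the $Q$-clusters have more than $\sqrt n$
vertices. A smaller one that is not a tree contains a cross whose
removal leaves it connected. The Mecke formula bounds the mean number
of such crosses in the same way.
\end{proof}

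\begin{lemma}\label{bk-lem}
Under any tame law, the mean number of complex loops visiting a given
cell is at most $CnK^{d-7/6}+CK^d\sqrt n$.
\end{lemma}

\begin{proof}
We use the argument of Burton and Keane~\cite{bk}. Let $Q$ be the
concentric cube of side $3K$. For $b\in Q\sm\partial Q$ let $N_b$ count
the $Q$-clusters that meet both $b$ and $\partial Q$. A complex loop
visiting the cell visits a $Q$-cluster that is not a tree, or one that
joins the cell to $\partial Q$. So the number of such loops is at most
$K^{-1}\sum_bN_b+\xi_Q+\xi_Q'$.

Call a vertex not in $\partial Q$ a \emph{trifurcation} if its removal
leaves at least three parts of its $Q$-cluster that meet $\partial Q$.
There are at most $n|\partial Q|$ trifurcations. Take vertices $u,v,v'$
of block $b$ in three different clusters counted by $N_b$. Adding
crosses on $uv$ and $uv'$ makes $u$ a trifurcation. By the Mecke
formula and Cauchy--Schwarz,
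\begin{align*}
c\beta^2\,\EE\sum_b(N_b-2)_+^3
&\leq\EE\sum_{u\text{ trifurcation}}\deg(u)^2\\
&\leq (n|\partial Q|)^{1/2}\Big(\EE\sum_u\deg(u)^4\Big)^{1/2}
\leq CnK^{d-1/2}.
\end{align*}
H\"older's inequality now gives $\EE\sum_bN_b\leq CnK^{d-1/6}+CK^d$.
\end{proof}

\subsection{Changing the profile}

We will need slightly more general weights for the red loops. Let
\begin{equation}\label{psi}
\psi(\gamma)=\log\theta\cdot\one\{\gamma\text{ is complex}\}
+t|\gamma|\,\one\{|\gamma|\leq k\},\qquad 0\leq t\leq\frac1{nk},
\end{equation}
where $|\gamma|$ is the length of the cycle. We may also specify a set
$P$ of vertices, the \emph{pins}, and put $\psi(\gamma)=0$ for the
cycles that meet $P$. From now on the red crosses have the tame law with
weight $\exp\sum_\gamma\psi(\gamma)$, and $R_\La$ is its normalizing
constant. Lemma~\ref{col-lem} is the case $t=0$, $P=\varnothing$.

Let $\Psi(Q)$ be the sum of $\psi$ over the red loops that visit $Q$.
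Define $R^Q_\La$ like $R_\La$ but with these loops omitted. The omission
makes the crosses inside $Q$ an independent Poisson process. Also,
$R^Q_\La$ is unaffected if we delete edges inside $Q$, or change $x_b$
at a site $b\in Q$ whose neighbours in $\La$ all lie in $Q$. Jensen's
inequality gives
\begin{equation}\label{jensen}
0\leq\log R_\La-\log R_\La^Q\leq\EE\,\Psi(Q),
\end{equation}
where $\EE$ refers to the red law. By Lemma~\ref{bk-lem}, under any tame
law,
\begin{equation}\label{few}
\EE\,\Psi(Q)\leq\delta Tj\quad\text{if $Q$ is a union of $j$ cells.}
\end{equation}

Next let $\cF_\La=\log F_\La-nH_\La$. This is non-positive, and
$\cF_\La\leq\cF_S+\cF_{\La\sm S}$ for $S\se\La$. To \emph{reset $x$ to
$\phi$ on $S$} means to replace $x_b$, for $b\in S$, by the multiple of
$1/n$ nearest to $x_\phi$.

\begin{lemma}\label{reset-lem}
Let $a_\phi\leq c$, and obtain $x'$ by resetting $x$ to $\phi$ on $S$.
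Then
\[
\cF_\La(x')\geq\cF_{\La\sm S}(x)
-Cn\sum_{b\in\La\sm S}(x_b-x_\phi)^2e^{-c\,\dist(b,S)}
-C(na_\phi+1)|S| .
\]
\end{lemma}

\begin{proof}
For the term $H$ this follows from~\eqref{wells}. For $F$, raise the
rate on the white edges meeting $S$ continuously from $0$ to $1/q$. A
new cross spoils a forest exactly when its ends are already connected.
Being a forest is a decreasing event, so Harris' inequality gives
\begin{equation}\label{forest}
\log F_{\La\sm S}-\log F_\La\leq
\frac\beta q\sum_{uv\text{ white, meeting }S}\Pr(u\leftrightarrow v).
\end{equation}
Here $\Pr$ refers to unconditioned white crosses.

By~\eqref{subcrit} there is $r<1$ such that $\la(1-x'_b)/q>r$ implies
$|x'_b-x_\phi|\geq c$. Let $\mathcal B$ be the set of sites where
$\la(1-x'_b)/q>r$. Summing over self-avoiding paths from $u$, stopped
on reaching $v$ or a site touching $\mathcal B$, gives
\begin{equation}\label{paths}
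\Pr(u\leftrightarrow v)\leq C/n+Cr^{\dist(u,\mathcal B)} .
\end{equation}
Insert this in~\eqref{forest}.
\end{proof}

\section{The critical point}\label{crit-sect}

\subsection{Existence of a stable phase}

This subsection makes no reference to loops, and its constants depend
only on $d$. Let $\Phi$ be a non-empty subset of $\{+,-\}$, the
\emph{phases}. For each finite $A\subset\ZZ^d$ let $W_A$ be a real
function of the \emph{labellings} $s\in(\Phi\cup\{0\})^A$. We assume
translation invariance and $W_\varnothing=0$. Write $e(A,B)$ for the
number of touching pairs in $A\times B$, and $e(A)=e(A,A^{\mathrm c})$.
We make four assumptions.
\begin{enumerate}[label=(W\arabic*)]
\item If $\sum_jr_j\one_{A_j}=\one_A$ with $r_j\geq0$, then
\[
W_A\leq\sum_jr_j\big(W_{A_j}+\eta\,e(A_j,A\sm A_j)\big).
\]
\item Let $(A_j)$ be a partition of $A$, and let $D$ be the set of
points of $A$ that touch another part. If $s$ equals one phase
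throughout $D$, then $W_A(s)\geq\sum_jW_{A_j}(s)-\eta|D|$.
\item Changing one label changes $W_A$ by at most $M$.
\item $|W_{\{i\}}(\phi)|\leq\eta$ for $\phi\in\Phi$, while
$W_{\{i\}}(0)\leq-\tau$. If $|\Phi|=2$, then also
$W_{\{i,j\}}(+,-)\leq-\tau$ for adjacent $i,j$.
\end{enumerate}

We use the standard contours; see \cite[Section~7.2]{fv}. Take a
labelling of $\ZZ^d$ equal to a phase $\phi$ off a finite set. A point
is \emph{correct} if it and all points touching it carry the same phase.
A \emph{contour} $\G$ is a component, under touching, of the other
points, together with its labels. Let $\bar\G$ be the union of $\G$ and
the finite components of its complement. Each component of the
complement carries a single phase along its boundary. Every point not
labelled $\phi$ lies in $\bar\G$ for some \emph{external} contour,
meaning one for which $\bar\G$ is maximal. External contours have outer
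phase $\phi$. At most $C^j$ contours have $|\G|=j$ and $0\in\bar\G$.

We need three sums of $e^{W_A(s)}$. In each, $s$ is extended by $\phi$
outside $A$.
\begin{itemize}
\item $Z^\phi(A)$ is over those $s$ all of whose contours have
$\bar\G\se A$.
\item $\hat Z^\phi(A)$ is over those $s$ that equal $\phi$ on
$\partial A$.
\item For a contour $\G$ with outer phase $\phi$, $Z(\G)$ is over those
$s$ on $A=\bar\G$ that have $\G$ as a contour.
\end{itemize}

\begin{proposition}\label{ps-prop}
Suppose $M\geq\eta\geq1$ and $\tau\geq C(\eta+\log M)$. Then some
$\phi\in\Phi$ is \emph{stable}, meaning that
$Z(\G)\leq e^{-c\tau|\G|}\hat Z^\phi(\bar\G)$ for all contours $\G$
with outer phase $\phi$.
\end{proposition}

\begin{proof}
Let $\mu^\phi_A$ be the probability measure associated with
$Z^\phi(A)$. Call a non-empty $A$ \emph{$\phi$-pure} if
$\mu_A^\phi(s_i\neq\phi)\leq\eta/M$ for all $i\in A$. With a constant
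$C_1$ to be fixed in Step 1, let
\[
p=\sup\Big\{\frac{\log Z^\phi(A)-C_1\eta\,e(A)}{|A|}:
\phi\in\Phi,\ A\text{ is $\phi$-pure}\Big\}.
\]
Singletons are pure. Together with (W1) and (W4) this gives
$|p|\leq C\eta$.

\emph{Step 1.} Let $\phi$ be a phase for which the supremum over $A$
equals $p$. We claim that for every finite $B$,
\begin{equation}\label{lower}
\log\hat Z^\phi(B)\geq p|B|-C\eta\,e(B).
\end{equation}
Let $A$ be $\phi$-pure, $\mu=\mu^\phi_A$ and $B^\circ=B\sm\partial B$.
Stack the translates $A+y$, $y\in\ZZ^d$, at independent uniform
heights, as in Matheron's dead leaves model. Let $B_y$ be the set of
points of $B^\circ$ at which $A+y$ is on top. These sets and the
singletons of $\partial B$ partition $B$. Two touching points have
different top translates with probability at most $e(A)/|A|$. So the
set $D$ of (W2) satisfies
\[
\EE|D|\leq Ce(B)+C|B^\circ|\,e(A)/|A| .
\]

Label $\partial B$ by $\phi$, and label the sets $B_y$ using
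independent translated samples from $\mu$. For $A'\se A$ let
$\mathcal G(A')$ be the Shannon entropy of the marginal of $\mu$ on $A'$
plus the $\mu$-mean of $W_{A'}$. Thus $\mathcal G(A)=\log Z^\phi(A)$. By
purity, on average at most $|D|\eta/M$ labels in $D$ differ from
$\phi$. The Gibbs variational principle and (W2)--(W4) give
\[
\log\hat Z^\phi(B)\geq\sum_y\mathcal G(B_y-y)-3\eta|D|-\eta|\partial B| .
\]
Now average over the heights. Every point of $A$ is covered by the sets
$B_y-y$ exactly $|B^\circ|/|A|$ times on average. Apply Shearer's
inequality to the entropies and (W1) to the means. This yields
\[
\EE\sum_y\mathcal G(B_y-y)\geq
\frac{|B^\circ|}{|A|}\,\mathcal G(A)-C\eta\,\EE|D| .
\]
Hence, for a suitable $C_1=C_1(d)$,
\[
\log\hat Z^\phi(B)\geq
|B^\circ|\,\frac{\log Z^\phi(A)-C_1\eta\,e(A)}{|A|}-C\eta\,e(B).
\]
Taking the supremum over $A$ proves~\eqref{lower}.

\emph{Step 2.} We claim that for every phase $\phi$ and every finite
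$A$,
\begin{equation}\label{upper}
\log Z^\phi(A)\leq p|A|+C_1\eta\,e(A).
\end{equation}
A contour $\G$ contains at least $c|\G|$ disjoint singletons or pairs
of the kinds that cost $\tau$ in (W4). So
$W_\G\leq(C\eta-c\tau)|\G|$ by (W1). If~\eqref{upper} holds for the
components of $\bar\G\sm\G$, another use of (W1) gives
\begin{equation}\label{contour}
Z(\G)\leq\exp\big(p|\bar\G|-c\tau|\G|\big).
\end{equation}

Suppose that $(A,\phi)$ violates~\eqref{upper}, with $|A|$ minimal.
Under $\mu_A^\phi$, the probability that $\G$ is an external contour is
at most
\[
e^{C\eta|\G|}\,Z(\G)\,Z^\phi(A\sm\bar\G)/Z^\phi(A)\leq e^{-c\tau|\G|}.
\]
Here we used minimality in the numerator, the violation in the
denominator, and $e(A\sm\bar\G)\leq e(A)+C|\G|$. Summing over $\G$ shows
that $A$ is $\phi$-pure. But pure sets satisfy~\eqref{upper} by the
definition of $p$, a contradiction.

Thus~\eqref{contour} holds for all contours. Comparing it
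with~\eqref{lower} for $B=\bar\G$ finishes the proof.
\end{proof}

\subsection{Application to the profile}

Let $\Phi=\{\phi:Ka_\phi\leq\alpha\}$. Give a cell $Q$ the label
$\phi\in\Phi$ if
\[
\sum_{b\in Q}(x_b-x_\phi)^2\leq\delta K^d,
\]
and the label $0$ if there is no such $\phi$. We identify a set $A$ of
cells with its union. Let $e^{W_A(s)}$ be the sum of $w_A(x)$ over the
profiles with labelling $s$.

\begin{lemma}\label{ax-lem}
Conditions \textup{(W1)--(W4)} hold with $M=CnK^d$ and
\[
(\eta,\tau)=\begin{cases}
(C\alpha T,\ c\delta^{1-1/d}T)&\text{if }|\Phi|=2,\\
(C\delta T,\ c\alpha T)&\text{if }|\Phi|=1.
\end{cases}
\]
They also hold in the presence of pins.
\end{lemma}

In both cases $\eta/\tau\leq C\delta^{1/(2d)}$, so
Proposition~\ref{ps-prop} applies when there are no pins. Note that
$a_\phi=0$ if $\Phi=\{\phi\}$.

\begin{proof}
(W1). We use Finner's inequality~\cite{finner}. It states that
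$\int\prod_jf_j^{r_j}\leq\prod_j(\int f_j)^{r_j}$ on a product space,
if $f_j\geq0$ is a function of a set of coordinates and these sets,
with weights $r_j$, cover each coordinate exactly once. For probability
measures, `at most once' suffices. In dual form, the relative entropy
of a law with respect to a product measure is at least the
$r_j$-weighted sum of those of its marginals.

Each edge is covered at most once, so $\cF_A\leq\sum_jr_j\cF_{A_j}$.
Let $D_j$ consist of the cells of $A_j$ that touch $A\sm A_j$. A red
loop visiting $A_j$ either visits $D_j$, or is also a loop of the
configuration restricted to $A_j$. Write $\log R_A$ as the mean of
$\sum_\gamma\psi(\gamma)$ minus a relative entropy, and use the dual
form. This gives
\[
\log R_A\leq\sum_jr_j\big(\log R_{A_j}+\EE\,\Psi(D_j)\big).
\]
By~\eqref{few}, the inequality in (W1) holds for $\log w_A(x)$. Finner's
inequality for counting measure passes it on to $W_A$.

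(W2). Let the phase on $D$ be $\phi$. Let $S_r$ be the set of sites of
$A$ within distance $r$ of a site adjacent to another part. Then
$S_{K/2}\se D$. For $1\leq r\leq K/4$, obtain $x'$ by resetting $x$ to
$\phi$ on $S_r$. This preserves the labels. No edge over $A\sm S_r$
joins different parts, so $\cF_{A\sm S_r}(x)\geq\sum_j\cF_{A_j}(x)$. The
average over $r$ of the error in Lemma~\ref{reset-lem} is at most
\[
Cn\big(K^{-1}\delta K^d+K^de^{-cK}+(a_\phi+1/n)K^d\big)|D|
\leq C(\delta+Ka_\phi)T|D| .
\]
Choose $r$ for which it is no larger. By~\eqref{jensen}
and~\eqref{few},
\[
R_A(x')\geq R^D_A(x')=\prod_jR^{D\cap A_j}_{A_j}(x)
\geq e^{-\delta T|D|}\prod_jR_{A_j}(x).
\]
The factors $h_n$ and the multiplicity of the map $x\mapsto x'$ cost
only $n^{CK^d|D|}$.

(W3). Changing the profile in one cell changes $\cF$ by at most
$CnK^d$, by~\eqref{forest}. It changes $\log R$ by at most $C\delta T$,
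by~\eqref{jensen} and~\eqref{few}.

(W4). The lower bound on $W_{\{i\}}(\phi)$ follows from
Lemma~\ref{reset-lem} and $R\geq1$. On one or two cells,
$\log w\leq-nH+C\delta T$ by~\eqref{jensen} and~\eqref{few}. If the
left side of~\eqref{iso} exceeds $\delta K^d$, then
$H\geq c\delta^{1-1/d}K^{d-1}$. The only other case is a cell labelled
$0$ that is close to $x_\phi$ for some $\phi\notin\Phi$. Then
$H\geq ca_\phi K^d\geq c\alpha K^{d-1}$ by~\eqref{wells}.
\end{proof}

To reach conclusions about $\PP$, we tilt the model by $e^{tY}$ with
$t>0$ small. We use two choices of $Y$.
\begin{enumerate}[label=(\alph*)]
\item $Y$ is the number of red vertices in cycles of length at most
$k$. This tilt is already allowed for in~\eqref{psi}.
\item Fix a phase and a finite set $X$ of cells. Then $Y$ counts the
translates of $X$, with bounding box inside $A$, on which no cell
carries that phase. Here we take $t=0$ in~\eqref{psi} and add $tY$ to
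$W_A$.
\end{enumerate}
For $t$ small, depending on $X$, the tilt (b) preserves (W1)--(W4) up to
a factor 2 in the parameters. Indeed, a box inside $A$ that meets both
$A_j$ and $A\sm A_j$ contains a pair counted by $e(A_j,A\sm A_j)$.

Let $A$ be a large cube of cells, with union $\La$. Let $\nu^\phi$ be
the following law of the colours and red crosses. The pins $P$ are the
vertices in the four outer layers of cells. The profile has weight
$w_A$, including the tilt, and is conditioned to have label $\phi$ on
the five outer layers. In case (a), cycles meeting $P$ are not counted
in $Y$ under $\nu^\phi$.

These boundary conditions change the logarithm of the partition
function by $o(|A|)$. That logarithm is convex in $t$, with derivative
$\nu^\phi(Y)$. Therefore
\begin{equation}\label{transfer}
\log\EE[e^{tY}]\leq t\,\nu^\phi(Y)+o(|A|).
\end{equation}

Call a finite set $X\subset\ZZ^d$ \emph{sparse} if every cube of side
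$r$ contains at most $2^{d+4}r$ of its points.

\begin{lemma}\label{sparse-lem}
If $\phi$ is stable for the tilted weights and $X\se A$ is sparse, then
\[
\nu^\phi(\text{no cell of $X$ has label $\phi$})\leq e^{-c'n|X|}.
\]
\end{lemma}

\begin{proof}
Suppose that $\G_1,\dots,\G_j$ are external contours. The sets
$\bar\G_i$ contain no pins. Cut them out using (W1), replace $Z(\G_i)$
by $\hat Z^\phi(\bar\G_i)$, and glue back using (W2). This shows that
the event has probability at most $\exp(-c\tau\sum_i|\G_i|)$.

On the event of the lemma, $X$ is covered by sets $\bar\G_i$ that each
meet $X$. Sparseness gives $\sum_i|\G_i|\geq c|X|$. So the probability
is at most
\[
e^{-c\tau|X|}\Big(1+\sum_{\G:\,0\in\bar\G}e^{-c\tau|\G|}\Big)^{|X|}.
\qedhere
\]
\end{proof}

\begin{proposition}\label{lc-prop}
There is $\lc$, with $|\lc-\la_*|\leq\alpha/K$, such that
Theorem~\ref{main}\textup{(iii)} holds and the following is true. For
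either tilt and all sufficiently small $t$, the phase $-$ is stable if
$\la<\lc$, and the phase $+$ is stable if $\la>\lc$.
\end{proposition}

\begin{proof}
Let $\mathcal A_\phi$ be the event that at least $(1-\delta)|A|$ cells
have label $\phi$. Call $\phi\in\Phi$ \emph{present} at $\la$ if
$\limsup|A|^{-1}\log\PP(\mathcal A_\phi)=0$. If $\phi$ is stable, then
$\nu^\phi(\mathcal A_\phi)\geq1/2$ by Lemma~\ref{sparse-lem}, and hence
$\PP(\mathcal A_\phi)\geq e^{-t|V|-o(|A|)}$. So a phase that is stable
for arbitrarily small $t$ is present. In particular some phase is
present. If only one is, it is stable for all small $t$.

Fix colours in $\mathcal A_\phi$. Compare the law of the crosses with
Poisson processes of rate $1$ on red edges and $1/q$ on white edges.
The relative entropy is at most $\EE\Psi(\La)-\log F_\La$. This is at
most $C\delta|V|$, by~\eqref{few}, \eqref{forest} and~\eqref{paths}.
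Consequently
\[
\EE\big[|\om|\,\big|\,\mathcal A_\phi\big]
=\la|V|\big(e_\phi+O(\sqrt\delta)\big),
\qquad e_\phi=\tfrac12\big(x_\phi^2+(1-x_\phi)^2/q\big).
\]
Now $z(\la')-z(\la)=\lim|V|^{-1}\log\EE[(\la'/\la)^{|\om|}]$. Restrict
to $\mathcal A_\phi$ and use Jensen's inequality. If $\phi$ is present,
it follows that $[z'(\la-),z'(\la+)]$ contains a point within
$C\sqrt\delta$ of $e_\phi$.

At $\la_*$ we have $e_+-e_-=(\theta-2)^2/(2\theta q)>0$. Both phases
belong to $\Phi$ only when $|\la-\la_*|\leq\alpha/K$, and $\la z'(\la)$
is non-decreasing. So $-$ cannot be present to the right of a point
where $+$ is present. Let $\lc$ be the infimum of the points where $+$
is present. Then only $-$ is present below $\lc$, and only $+$ above it.
Letting $\la\to\lc$ from each side gives (iii).
\end{proof}

\subsection{Dyadic sets}\label{dyadic-sect}

Our sparse sets come from a renormalization scheme of the kind used
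in~\cite{rath}. Fix a large odd integer $J=J(d)$. The \emph{$j$-boxes}
are the cubes of side $J^j$ that tile $\ZZ^d$, with one centred at a
chosen origin. Each $(j+1)$-box consists of $J^d$ $j$-boxes, its
\emph{children}. Given a set of \emph{bad} points, call a larger box
\emph{bad} if at least two of its children are bad, and \emph{good}
otherwise.

A \emph{dyadic set} in a $j$-box is obtained by choosing two children,
then two children of each of these, and so on. It has $2^j$ points, and
there are at most $C^{2^j}$ choices. A cube of side $r$ contains at most
$2^{d+1}r$ of the points. The set therefore remains sparse if each point
is moved by at most 3. A bad box contains a dyadic set of bad points.

Suppose that a path of touching bad points reaches distance $J^j$ from
its start. Then some bad $j$-box lies within distance $J^j$ of the
start. For the induction step, apply this to the parts of the path that
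begin at distances $0,4J^j,8J^j,\dots$. We get more than $3^d$ distinct
bad $j$-boxes, lying in $3^d$ boxes of the next level. Two of them have
the same parent.

\section{Small cycles}\label{small-sect}

In this section $\la<\lc$ and we work with $\PP$. Take $\zeta$ so small
that $\la(1/\theta+\theta\zeta)\leq1-c$. Call a site $b$ \emph{calm} if
$b\in\La$ and $|x_b-x_-|\leq\zeta$. On calm sites the unweighted Poisson
graphs of both colours are subcritical. Let $n_1=\lceil\log^2n\rceil$.
Call a vertex \emph{active} if its cluster is not a tree or has more
than $n_1$ vertices.

\subsection{Local estimates}

In the next two proofs, $B_j$ is the set of sites within distance $j$
of $b$.

\begin{lemma}\label{active-lem}
Condition on colours for which all sites within distance $r$ of $b$ are
calm. Condition also on the crosses that have an end further from $b$.
Then the mean number of active vertices in block $b$ is at most
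$Cn(e^{-c\sqrt r}+n^{-1/3})$.
\end{lemma}

\begin{proof}
We may assume that $r$ is large and $r\leq n_1^2$. The white crosses
are dominated by a subcritical Poisson graph, by Harris' inequality.
This gives the bound for white vertices.

Let $y_j$ be the mean number of active red vertices in $B_j$. A complex
loop visiting $B_j$ visits a $B_j$-cluster that is not a tree, or one
that has an active vertex in $B_j\sm B_{j-1}$. By Lemma~\ref{xi-lem}, for
$1\leq j\leq r-2$,
\begin{equation}\label{shell}
\EE\,\Psi(B_j)\leq C(y_j-y_{j-1})+Cj^d\sqrt n .
\end{equation}
If we condition only on the colours, this holds for all $j$ and all
profiles.

The red crosses inside $B_j$ have relative entropy at most
$\EE\Psi(B_j)$ with respect to $\PP_1$. Let $Y_j$ count the red vertices
in $B_j$-clusters of size greater than $\sqrt r$. Under $\PP_1$, explore
the clusters one at a time and compare each with a subcritical branching
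process. This gives $\log\EE_1[e^{cY_j}]\leq Cnr^de^{-c\sqrt r}$. By the
entropy inequality,
\[
\EE Y_j\leq C\,\EE\Psi(B_j)+Cnr^de^{-c\sqrt r}.
\]
An active red vertex not counted by $Y_j$ lies in a $B_j$-cluster of
size at most $\sqrt r$, which is not a tree or meets $B_j\sm B_{j-1}$.
Therefore
\[
y_j\leq C\sqrt r\,(y_j-y_{j-1})+y^*,\qquad
y^*=Cr^{d+1}\big(ne^{-c\sqrt r}+\sqrt n\big).
\]
Equivalently, $y_{j-1}-y^*\leq(1-c/\sqrt r)(y_j-y^*)$. Iterating from
$j=r-2$ down to $j=1$ gives the bound on $y_0$.
\end{proof}

The label $-$ controls the profile only on average over a cell, and it
allows thin supercritical tubes. We now rule these out.

\begin{lemma}\label{calm-lem}
Let $Q^+\se\La\sm\partial\La$ consist of the cell containing $b$ and the
cells touching it. Given the profile outside $Q^+$, the probability that
all cells of $Q^+$ have label $-$ while $b$ is not calm is at most
$e^{-c'n}$.
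\end{lemma}

\begin{proof}
Take a profile in this event, and let
$\Sigma_r=\sum_{b'\in B_r}(x_{b'}-x_-)^2$. Then $\Sigma_1>\zeta^2$ and
$\Sigma_K\leq3^d\delta K^d$. Let $r\leq K$ be the largest integer with
$\Sigma_r>24^d\delta r^d$. We have $r<K/8$, and
$\Sigma_j\leq C\delta j^d$ for $r\leq j\leq K$. In particular
$\delta r^d\geq c$. From~\eqref{iso},
\[
H_{B_r}(x)\geq c\delta^{1-1/d}r^{d-1}\geq c .
\]

For $r\leq j<2r$, reset the profile to $-$ on $B_j$. Bound the change
in $\cF$ by Lemma~\ref{reset-lem}. Bound the change in $\log R$
by~\eqref{jensen} with $Q=B_{j+1}$, followed by~\eqref{shell} and
Lemma~\ref{active-lem}. We find that $n^{-1}\log w$ increases by at least
\[
H_{B_r}(x)-C\sum_{b'\in B_K}(x_{b'}-x_-)^2e^{-c\sqrt{|\dist(b,b')-j|}}
-C\alpha r^{d-1}-Ce^{-c\sqrt K}-C'n^{-1/3}.
\]
The average of the sum over $j$ is at most $C\delta r^{d-1}$. Since
$\alpha$ is much smaller than $\delta^{1-1/d}$, for some $j$ the weight
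is multiplied by at least $e^{cn}$. There are only $(n+1)^{CK^d}$
profiles on $Q^+$, so the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(i)}

Group the cells into cubes of side $L_1=Kn_1^2$ sites, called
\emph{regions}. For a region $B$ let $B^{(j)}$ be the concentric cube of
side $(2j+1)L_1$. Call a site \emph{crowded} if more than $\zeta n$
vertices of its block lie in clusters of size greater than $n_1$. Call
$B$ \emph{bad} if a self-avoiding path of $L_1$ crosses starts in $B$.
Away from $\partial\La$, a bad region has one of four types.
\begin{enumerate}
\item Some cell in $B^{(3)}$ does not have label $-$.
\item All those cells have label $-$, but some site in $B^{(2)}$ is not
calm.
\item All sites in $B^{(2)}$ are calm, but some site in $B^{(1)}$ is
crowded.
\item No site in $B^{(1)}$ is crowded, but $B$ is bad.
\end{enumerate}

Below, $\epsilon_n$ denotes a quantity tending to $0$ as $n\to\infty$.
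Type (2) has probability at most $\epsilon_n$ given the profile outside
$B^{(3)}$, by Lemma~\ref{calm-lem}. Type (3) has probability at most
$CL_1^dn^{-1/3}\leq\epsilon_n$ given the colours and the crosses not
inside $B^{(3)}$, by Lemma~\ref{active-lem}.

For type (4), forget the colours and condition on the crosses not inside
$B^{(3)}$. Count paths with the Mecke formula, adding their crosses in
order. A cross multiplies $\theta^\ell$ by $1/\theta$ if it joins two
clusters, and by at most $\theta$ otherwise. If no site is crowded at the
end, then none is crowded at any earlier stage. So at most $\zeta\Delta$
choices of the next vertex lie in the current cluster. Type (4) therefore
has conditional probability at most
\[
nL_1^d(\la/\theta+\la\theta\zeta)^{L_1}\leq\epsilon_n .
\]
For $\la<1/(2\theta)$, the same count with $\la\theta<1/2$ per step
bounds the probability that $B$ is bad. In that range the division into
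types is not needed.

Apply Section~\ref{dyadic-sect} to the lattice of regions, with origin
at the region of a vertex $u$. Suppose that the cluster of $u$ has
diameter at least $10L_1J^j$. Then one of the $3^d$ central $j$-boxes is
bad. Hence there is a subset $X$ of a dyadic set, with $|X|\geq c2^j$,
whose regions have a common type and disjoint cubes $B^{(3)}$. There are
at most $C^{2^j}$ choices for $X$ and the type.

Fix one choice. We claim that the number of vertices $u$ for which it
occurs has density at most $\epsilon_n^{|X|}$. For type (1), choose an
offending cell in each $B^{(3)}$. There are $(7n_1^2)^{d|X|}$ ways to do
so, and each gives a sparse set of cells. The claim follows
from~\eqref{transfer} with tilt (b), Proposition~\ref{lc-prop} and
Lemma~\ref{sparse-lem}.

For the other types, split the translates of $X$ into finitely many
classes, within each of which the cubes $B^{(3)}$ are disjoint. Any $i$
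translates in a class occur together with probability at most
$\epsilon_n^{|X|i}$. If $Y$ counts the occurrences in a class of size
$N$, then $\EE[e^{tY}]\leq(1+(e^t-1)\epsilon_n^{|X|})^N$. This proves the
claim.

Summing over the choices, the vertices in clusters of diameter at least
$10L_1J^j$ have density at most $e^{-2^j}$. A cycle longer than $k$ lies
in a cluster of diameter at least $(k/n)^{1/d}-1$, and (i) follows. \qed

\section{Large cycles}\label{large-sect}

Now let $d\geq3$ and $\la>\lc$, and fix $k$. If $\la\leq\theta^2$, let
$\nu=\nu^+$ with tilt (a), where $t$ is so small that $+$ is stable. If
$\la>\theta^2$, call every vertex red. In that case let $\nu$ have the
same pins, and the weights~\eqref{psi} with $\log\theta$ assigned to all
cycles that miss $P$, complex or not. Inequality~\eqref{transfer} holds
in both cases. Until the last paragraph of the proof, all vertices
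considered are red.

Let $U$ be the union of the cycles that meet $P$. The other cycles are
\emph{holes}. Our aim is to show that $U$ is large. Let
$I=[0,c_1/n]\se[0,\beta_0]$, where $c_1$ is a small constant fixed in
Lemma~\ref{sound-lem}. A vertex is \emph{quiet} if it has no cross
during $I$. Let $U_0$ be the set of quiet vertices in $U$. For a set
$U'$ of vertices write
\[
\cE_{U'}(f)=\frac1n\sum_{uv\in E:\ u,v\in U'}(f(u)-f(v))^2 .
\]

\subsection{Cycles that miss the pins}

Holes are common, since every tree cluster away from $P$ is one. But a
\emph{few} holes are unlikely to cover much of a set that is well
connected to $P$.

\begin{proposition}\label{hole-prop}
Condition on the colours. Let $S$ be a set of vertices, and let
$L,N\geq1$ be integers with $|S|\leq C_*LN$. Let $\mathcal H$ be the
event that
\begin{equation}\label{hardy}
\sum_{u\in S\cap U'}f(u)^2\leq C_*\,\cE_{U'}(f)
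\end{equation}
for all $U'\supseteq U_0$ and all $f$ vanishing on $P$, and that some
family of at most $N$ holes contains at least $4LN$ quiet vertices of
$S$. Then
\[
\nu(\mathcal H\mid\text{colours})\leq(CC_*^2/\sqrt L)^N .
\]
\end{proposition}

\begin{proof}
On $\mathcal H$, list the quiet vertices of $S$ along each of these
holes. The lists contain $N$ disjoint runs of $2L$ consecutive entries.
Choose one vertex from the first half of each run. This gives $L^N$
different sets $P_1\se S\sm P$ of size $N$.

Given $P_1$, the \emph{excursion} of $v\in P_1$ is the sequence
$v,\pi v,\pi^2v,\dots$, stopped just before the next element of
$P\cup P_1$. Let $\mathcal H(P_1)$ be the event that~\eqref{hardy} holds
as stated, that $P_1\cap U=\varnothing$, and that every excursion
contains at least $L$ quiet vertices of $S$. Suppressing the colours, we
have shown that
\begin{equation}\label{count}
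L^N\nu(\mathcal H)\leq\sum_{P_1}\nu(\mathcal H(P_1)).
\end{equation}
Fix $P_1$, and let $\nu_1$ be the law of the crosses with pins
$P\cup P_1$. Since $0\leq\psi\leq\log(2\theta)$, we have
$\nu\leq(2\theta)^N\nu_1$.

We now use an exposure as in~\cite{oai}. To \emph{expose} $u$ is to
reveal the trajectory from $(u,0)$ to $(\pi u,\beta)$. First expose all
cycles that miss $P\cup P_1$; this determines the weight. Then expose the
excursions one at a time, in an order to be chosen. At a given stage, let
$P_1'$ be the unexposed part of $P_1$. Let $B$ be the set of unexposed
vertices outside $P\cup P_1$.

The unrevealed crosses form a Poisson process on the unexposed part of
space-time, conditioned on the event that $B$ contains no cycle. Without
this conditioning we can write $\pi=\tilde\varphi\circ\sigma$, exactly as
in \cite[Lemma~2.2]{bjo}. Here $\tilde\varphi$ is the product of the
revealed crosses, and $\sigma$ is an interchange process on the unexposed
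vertices. Its rates $c_s(u,v)\in\{0,1\}$ depend on the time $s$, and
$\sum_vc_s(u,v)\leq\Delta$.

Let $U'$ be the set of unexposed vertices with no revealed cross during
$I$. Then $c_s(u,v)=1$ for $s\in I$ and all edges $uv$ inside $U'$. On
$\mathcal H(P_1)$, the set $U'$ contains $U_0$ and the quiet vertices of
all unexposed excursions. We may therefore stop if~\eqref{hardy} fails
for $U'$.

Let $\Pi(u,v)=\one\{\pi u=v\}$, and let $\bar\Pi$ be its mean without the
conditioning. \emph{The mean of each minor of $\Pi$ is the corresponding
minor of $\bar\Pi$} (compare~\cite{dlm,oai}). This is true for a matrix
that is randomly either the identity or a fixed transposition, because
the two differ by rank one. It passes to independent products by the
Cauchy--Binet formula, and to $\pi$ by discretizing time.

Let $\Pi_B$ be the restriction of $\Pi$ to $B\times B$. Then
$\det(1-\Pi_B)$ is the indicator that $B$ contains no cycle. For
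$u\in B$ and $v\in P_1'$, replace row $u$ of $1-\Pi_B$ by the restriction
of $\Pi(v,\cdot)$ to $B$. The new determinant vanishes if $B$ contains a
cycle. Otherwise, by Cramer's rule, it is the indicator that $u$ lies on
the excursion of $v$. Both determinants are linear combinations of
minors of $\Pi$.

Let $f(u)$ be the conditional probability that $u$ lies on an excursion
from $P_1'$. So $f=1$ on $P_1'$, and $f=0$ outside $B\cup P_1'$. Taking
means in the last paragraph, and using Cramer's rule again, shows that
$f\bar\Pi=f$ on $B$. Consequently, in $\ell^2$,
\[
\tfrac12\big(\|f\|^2-\|f\bar\Pi\|^2\big)
\leq\langle f,f-f\bar\Pi\rangle\leq|P_1'| .
\]
Let $f_s$ solve the heat equation with rates $c_s$ and $f_0=f$. Put
\[
D_s=\sum_{\{u,v\}}c_s(u,v)(f_s(u)-f_s(v))^2 .
\]
The previous inequality says that $\int_0^\beta D_s\,ds\leq|P_1'|$. Since
$\|\partial_sf_s\|^2\leq2\Delta D_s$, we get $\|f_s-f\|^2\leq C|P_1'|$
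for $s\in I$. For such $s$ we also have
$\cE_{U'}(f)\leq2D_s/n+C\|f_s-f\|^2$. Averaging over $I$ gives
$\cE_{U'}(f)\leq C|P_1'|$. By~\eqref{hardy} and Cauchy--Schwarz,
\[
\sum_{u\in S\cap U'}f(u)\leq\big(CC_*|S|\,|P_1'|\big)^{1/2}.
\]

Hence, for some $v\in P_1'$, the conditional probability that its
excursion contains $L$ vertices of $S\cap U'$ is at most
$L^{-1}(CC_*|S|/|P_1'|)^{1/2}$. Expose this excursion next. Multiplying
over the $N$ stages,
\[
\nu_1(\mathcal H(P_1))\leq L^{-N}(CC_*|S|)^{N/2}(N!)^{-1/2}
\leq(CC_*/\sqrt L)^N .
\]
The sum in~\eqref{count} has at most $(eC_*L)^N$ terms, and the result
follows.
\end{proof}

\subsection{Giant clusters}

Divide the cells into \emph{tiles} of side $K_0$. A tile $Q$ is
\emph{rich} if some $Q$-cluster has at least $(m_*-\eps)n|Q|$ vertices in
all, and at least $4m_0n$ in each block. Choose one such cluster in each
rich tile, and let $\cL$ be their union.

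We can fix $\zeta$, $K_0$ and $m_0\in(0,\eps)$ with the following
property. Suppose that each block of a tile has at least
$(q/\theta-\zeta)n$ vertices. Suppose also that its edges carry
independent Poisson numbers of crosses, with mean at least
$(\la_*-\zeta)/\Delta$. Then
\begin{equation}\label{rich}
\Pr(\text{the tile is rich})\geq1-e^{-cn}.
\end{equation}

Indeed, a Poisson branching process with mean $\la_*q/\theta$ survives
with probability $m_*\theta/q$. Its spatial version is supercritical when
killed outside a fixed large cube, and a surviving population becomes
large. So for large $K_0$ and small $\zeta$, killing outside the tile
hardly changes the survival probability from most starting sites. By
\cite[Theorem~1.4]{bjr}, in a random graph with an irreducible kernel,
the proportion of vertices in the largest component is close to the
survival probability, up to an event of exponentially small probability.
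This gives the required total size. To reach every block, hold back a
small fraction of the crosses and add it in $dK_0$ rounds. In each round
a linear number of vertices in one block attaches a linear number in each
adjacent block, again with exponentially small probability of failure.

Let $Q_i^+$ consist of cell $i$ and the cells touching it. Call $i$
\emph{sound} if both of the following hold.
\begin{itemize}
\item Some family $\cC_i$ of rich tiles in $Q_i^+$, connected under
adjacency, covers more than a fraction $1-\eps$ of each cell of $Q_i^+$.
\item Each block in $Q_i^+$ has at most $m_0n$ vertices that are not
quiet.
\end{itemize}

\begin{lemma}\label{sound-lem}
Let $X$ be a subset of a dyadic set. Suppose its cells are at mutual
distance at least $7$, and lie in $A$ but not in its two outer layers.
Then $\nu(\text{no cell of $X$ is sound})\leq e^{-c'n|X|}$.
\end{lemma}

\begin{proof}
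There are boundedly many reasons for a cell not to be sound. It suffices
to prove the bound when all cells of $X$ fail for the same reason. The
crosses are dominated by a Poisson process of rate $C$. This handles the
second condition, provided $c_1$ is small.

Consider the first condition. If $\la>\theta^2$, the crosses in
$[0,\beta_0]$ dominate a Poisson process with mean $\la_*/\Delta$ per
edge, because $\la_*<\theta$. Then~\eqref{rich} gives the bound. Assume
from now on that $\la\leq\theta^2$.

One reason is that some cell within distance 2 of $i$ does not have label
$+$. This is covered by Lemma~\ref{sparse-lem}.

A second reason is that all these cells have label $+$, but
$H_{Q_i^+}>\sqrt\delta K^{d-1}$. Reset the profile to $+$ within distance
$r$ of $Q_i^+$, choosing $r\leq K/4$ as in the proof of (W2). The labels
are unchanged, and $\log w$ increases by at least
$(\sqrt\delta-C\alpha)T$. The map is at most $n^{CK^d}$ to one. Doing this
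for each $i\in X$ gives the bound.

In the remaining case, call a tile \emph{full} if $|x_b-x_+|\leq\zeta$
throughout it. All but a fraction $C\delta$ of the tiles in $Q_i^+$ are
full. By~\eqref{wells}, the set of full tiles has boundary at most
$C\sqrt\delta K^{d-1}$ inside $Q_i^+$. Let $\mathcal B_i$ be the event
that more than $c_2K^{d-1}$ full tiles are not rich. If $c_2$ is a small
constant and $\mathcal B_i$ fails, the isoperimetric inequality provides
$\cC_i$.

Fix the colours. Under $\PP_1$ the events $\mathcal B_i$ are independent,
and by~\eqref{rich} they have probability at most $e^{-cT}$. Let
$Q=\bigcup_{i\in X}Q_i^+$, and let $\EE^Q$ refer to the law with the
weights of loops visiting $Q$ omitted. By Cauchy--Schwarz,
\[
\nu\Big(\bigcap_{i\in X}\mathcal B_i\Bigm|\text{colours}\Big)
\leq\big(\EE^Q[e^{2\Psi(Q)}]\big)^{1/2}e^{-cT|X|/2}.
\]
By convexity, $\log\EE^Q[e^{2\Psi(Q)}]$ is at most the mean of $2\Psi(Q)$
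under the law tilted by $e^{2\Psi(Q)}$. That law is tame, so the mean is
at most $C\delta T|X|$ by~\eqref{few}. As $\delta$ is small, the bound
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}(ii)}

Declare the cells outside $A$, and those in its two outer layers, to be
good. Any other cell $i$ is \emph{good} if it is sound and each block of
$\cC_i$ has at most $2m_0n$ vertices of $\cL$ in holes. Otherwise it is
\emph{bad}. Call a block \emph{dense} if it has at least $m_0n$ vertices
in $U_0$. For a good cell, all blocks of $\cC_i$ are dense. We will show
that for every cell $o$,
\begin{equation}\label{goal}
\nu(o\text{ is bad})\leq e^{-c'n}.
\end{equation}
We use the boxes of Section~\ref{dyadic-sect} on the lattice of cells,
with origin $o$.

\emph{Energies.} Let $f$ be a function vanishing on $P$. For a declared
cell put $f_i=0$. For any other good cell, let $f_i$ be the average of
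$f$ over the vertices of $U_0$ in some chosen block of $\cC_i$. This too
is $0$ in the third layer. For a larger good box $B$, let $f_B$ be the
average of the values on its good children. Let $\cD_j$ be the sum of
$(f_B-f_{B'})^2$ over adjacent good $j$-boxes.

Adjacent blocks are completely joined, and the families $\cC_i$ of
adjacent sound cells intersect. Hence $\cD_0\leq C'\cE_{U_0}(f)/n$.

The children of two adjacent good boxes form a grid with at most two bad
points. A grid of dimension $d\geq3$ with all sides at least 2 remains
connected when two points are removed. Applying this to bounded subgrids,
we can extend the values to the bad points while increasing the energy by
a factor depending only on $d$. The discrete Poincar\'e inequality then
gives
\[
\cD_{j+1}\leq C(d)J^{2-d}\cD_j\leq\cD_j/8 ,
\]
since $d\geq3$ and $J$ is large.

\emph{A dyadic set of bad cells.} Suppose that $o$ is bad. There are only
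finitely many bad cells, so there is a largest bad box $B_0$ containing
$o$. Let $l$ be its level. Its parent is good, so $B_0$ has a good
adjacent sibling $B_0^*$. All larger boxes containing $o$ are good, and
their values $f_B$ tend to $0$. Therefore
$|f_{B_0^*}|\leq C\sum_{j\geq l}\cD_j^{1/2}$.

Now let $B$ be a bad box of positive level with a good adjacent box
$B^*$. Consider the good children of $B\cup B^*$ that are connected,
through good children, to those of $B^*$. At least two bad children of
$B$ are adjacent to this set. Otherwise the set would have at most two
neighbours in the grid. With them it would then fill the grid, and $B$
would be good.

Choose two such children, each with an adjacent good box from the set,
and repeat the construction with these. We arrive at a dyadic set $X$ of
$2^l$ bad cells $i$ in $B_0$, each with a good adjacent cell $i^*$. The
values of $f$ on consecutive starred boxes differ by at most $C$ times
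the square root of the energy of the children of $B\cup B^*$. A chosen
$j$-box contains $2^j$ points of $X$. By Minkowski's inequality,
\begin{equation}\label{leaves}
\Big(\sum_{i\in X}f_{i^*}^2\Big)^{1/2}
\leq C\sum_{j\geq0}(2^j\cD_j)^{1/2}
\leq C'\big(\cE_{U_0}(f)/n\big)^{1/2}.
\end{equation}
The set $X$ and the cells $i^*$ do not depend on $f$.

\emph{Its probability.} There is $X'\se X$, with $j=|X'|\geq c2^l$, whose
cells are at mutual distance at least 7 and are either all sound or all
not sound. There are at most $C^{2^l}$ choices of $X'$.
Lemma~\ref{sound-lem} covers the second case, so consider the first.

A sound bad cell $i$ is not in the third layer, since $Q_i^+$ would then
contain no holes. So $\cC_{i^*}$ is defined, and it meets $\cC_i$. Walk
through $\cC_i$ from a common block to the first block $b_i$ that has
more than $2m_0n$ vertices of $\cL$ in holes. At least $m_0n$ of these
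vertices are quiet. All earlier blocks on the walk are dense.

Let $S$ be the set of vertices in the blocks $b_i$, $i\in X'$. Compare
each value $f(u)$ in $b_i$ with the average over $U_0$ in the preceding
block, and compare that average with $f_{i^*}$. With~\eqref{leaves}, this
shows that~\eqref{hardy} holds for all $U'\supseteq U_0$, with a constant
$C_*=C'$. We may take $C_*\geq8/m_0$.

Fix the blocks $b_i$, in one of at most $(3K)^{dj}$ ways, and let $Q$ be
the union of their tiles. The vertices of $\cL\cap S$ lie in $j$ of the
$Q$-clusters. They therefore lie in at most $j+\xi_Q$ cycles. Choose $L$
so that the bound in Proposition~\ref{hole-prop} is at most $2^{-N}$, and
let $N=\lfloor m_0nj/(4L)\rfloor$. Then either $\mathcal H$ occurs or
$\xi_Q>N-j$.

Given the colours, the law tilted by $e^{\xi_Q}$ is tame. By convexity
and Lemma~\ref{xi-lem}, $\log\nu(e^{\xi_Q})\leq Cj\sqrt n$. So both
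alternatives have probability at most $e^{-c'nj}$. Summing over the
blocks, over $X'$ and over $l$ proves~\eqref{goal}.

\emph{Conclusion.} A good cell that was not declared contains at least
$(1-\eps)(m_*-3\eps)nK^d$ vertices of $U$. By~\eqref{goal},
$\nu(|U|)\geq(m_*-5\eps)|V|$ for large $\La$.

Suppose $\la\leq\theta^2$. By Lemma~\ref{sparse-lem}, the mean number of
red vertices under $\nu$ is at most $(x_++\eps)|V|$. By~\eqref{transfer},
under $\PP$ the red vertices in cycles of length at most $k$ have density
at most $x_+-m_*+6\eps$. Apply~\eqref{transfer} also with tilt (b), for
the phase $+$ and a single cell. This shows that the white vertices have
density at most $1-x_++\eps$. If $\la>\theta^2$, the same bounds hold with
$x_+$ replaced by $1$. In both cases the vertices in cycles of length at
most $k$ have density at most $1-m_*+7\eps$. The choice of $n$ did not
depend on $k$ or $\la$. Replacing $\eps$ by $\eps/8$ completes the
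proof. \qed

\begin{remark}
Theorem~\ref{main} does not describe the cycles at $\la=\lc$. Part (ii)
gives cycles whose lengths diverge with the volume, but it does not show
that they have length of order $|V|$. The proof needs $n$ to be large,
and it needs the two minima of $g$ at $\la_*$ to be distinct. It
therefore says nothing about uniqueness of the critical point when $n=1$,
or when $\theta\leq2$, where the transition is expected to be continuous.
\end{remark}

\end{document}
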